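# Pólya's inequalities on surfaces, and the extremality of the hemisphere for infinitely many eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, among simply connected spherical domains of area $2\pi$, the hemisphere minimizes the $k$-th Dirichlet eigenvalue and maximizes the $k$-th positive Neumann eigenvalue for every triangular number $k=1,3,6,10,\dots$. It is the only smooth optimizer. We also prove both Pólya inequalities for simply connected domains in the hyperbolic plane, and a bound for all Robin eigenvalues that contains the Neumann Pólya and Hersch–Payne–Schiffer inequalities. Finally, we show that the magnetic Pólya inequality of Frank, Loss and Weidl holds for all simply connected domains and fails for some perforated ones. The inequalities all follow from one integral identity and an index computation on the boundary circle.

## 1. Introduction

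Let $\mathbb M_K$ be the complete simply connected surface of constant curvature $K$. For a domain $\Omega\subset\mathbb M_K$ of finite area $|\Omega|$, let $\lambda_1\le\lambda_2\le\cdots$ be the Dirichlet eigenvalues. If $\Omega$ is bounded and Lipschitz and $\beta\in L^\infty(\partial\Omega;\mathbb R)$, let $\mu_0(\beta)\le\mu_1(\beta)\le\cdots$ be the eigenvalues for the Robin condition $\partial_\nu u+\beta u=0$. The Neumann eigenvalues are $\mu_j=\mu_j(0)$. Put
$$
N_D(\lambda)=\#\{j:\lambda_j<\lambda\},\qquad N_\beta(\lambda)=\#\{j:\mu_j(\beta)\le\lambda\},\qquad \alpha=\int_{\partial\Omega}\beta\,ds .
$$
Pólya's conjecture states that $\mu_k|\Omega|\le4\pi k\le\lambda_k|\Omega|$ for planar domains.

### Previous results

*The plane.* The conjecture was proved for tiling domains by Pólya [Po] and Kellner [Ke], and for the disk by Filonov, Levitin, Polterovich and Sher [FLPS]. Very recently Tang and Wang [TW1, TW2] proved both inequalities, in strict form, for simply connected planar domains. See also Baur [B2].

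*The sphere.* Pólya's inequalities hold on the hemisphere, whose spectrum is explicit [BB]. Optimal spherical domains of given area are classical for $\lambda_1$ and $\lambda_2$. They are also known for $\mu_1$ in the simply connected class [Ba, PrS], and for $\mu_2$ [BMN, LLZ]. I know of no earlier determination of an optimizer for an index $k\ge3$.

*The hyperbolic plane.* Dai and Zhao [DZ] proved the Dirichlet inequality for geodesic balls and sectors, in Laptev's stronger form $\lambda_k\ge|K|/4+4\pi k/|\Omega|$. For general domains the sharp Weyl constant was known only for averages of eigenvalues [St, DZ].

*Constant magnetic fields.* Frank, Loss and Weidl [FLW] bounded $N_D$ by the Landau density of states for tiling domains, and left other domains open. Baur [B1] settled the disk. Fournais, Frank, Goffeng, Kachmar and Sundqvist [FFGKS] bounded from below the number of Neumann and Robin eigenvalues under the lowest Landau level.

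*Robin conditions.* Sharp bounds in terms of $|\Omega|$ and $\alpha$ are known for the first three eigenvalues, in certain ranges of $\alpha$. See X. Wang and Z. Wang [WW] and the references there. For $K>0$ they found a transition at $\alpha=K|\Omega|-4\pi$, where the sharp bound for $\mu_2(\beta)$ is exactly $2K$. That exact value is the starting point of this paper.

### New results

**Theorem A.** *Let $\Omega\subsetneq\mathbb M_K$ be a simply connected domain of finite area, and let $\lambda>0$. If $K>0$, assume that $\lambda=l(l+1)K$ for an integer $l\ge1$. Then*
$$N_D(\lambda)<\frac{\lambda|\Omega|}{4\pi}.\tag{1}$$
*If $\Omega$ is bounded and Lipschitz, then for the same $\lambda$, and also for $\lambda=0$,*
$$N_\beta(\lambda)>\frac{\lambda|\Omega|}{4\pi}-\frac{\alpha}{2\pi}.\tag{2}$$
*In particular, in the Euclidean and hyperbolic planes,*
$$\lambda_k|\Omega|\ge4\pi k,\qquad\text{and}\qquad \mu_k(\beta)|\Omega|\le4\pi k+2\alpha\quad\text{whenever }\alpha\ge-2\pi k.\tag{3}$$

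For $\beta=0$, (3) is the pair of Pólya inequalities. For constant $\beta$ and $\alpha=-2\pi k$, it is the Hersch–Payne–Schiffer bound [HPS] for the $k$-th positive Steklov eigenvalue. For $K>0$ and $l=1$, (2) gives $\mu_k(\beta)\le2K$ at $\alpha=K|\Omega|-2\pi k$. For spherical domains, this extends the critical bound of [WW] to every $k$.

On the unit hemisphere, $l(l+1)$ has Dirichlet multiplicity $l$ and Neumann multiplicity $l+1$. Hence $\lambda_k=\mu_k=l(l+1)$ there when $k=l(l+1)/2$.

**Theorem B.** *Let $l\ge1$ and $k=l(l+1)/2$. Every simply connected domain $\Omega$ of area $2\pi$ in the unit sphere satisfies*
$$\lambda_k(\Omega)\ge l(l+1),\qquad\text{and, if it is Lipschitz,}\qquad\mu_k(\Omega)\le l(l+1).$$
*If $\Omega$ is smooth, equality in either inequality holds exactly when $\Omega$ is a hemisphere.*

The case $l=2$ is a spherical counterpart of the question whether the disk minimizes $\lambda_3$ [WK].

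For a constant magnetic field $B>0$ in $\mathbb R^2$, let $A=\frac B2(x\,dy-y\,dx)$, and consider the operator with quadratic form $\int|du-iAu|^2$. Its integrated density of states is $\mathfrak B(\lambda)=\frac B{2\pi}\#\{j\ge0:(2j+1)B<\lambda\}$.

**Theorem C.** *For this operator and every simply connected $\Omega\subset\mathbb R^2$ of finite area,*
$$N_D(\lambda)\le\mathfrak B(\lambda)|\Omega|\qquad\text{for all }\lambda.\tag{4}$$
*If $\Omega$ is also bounded and Lipschitz, then*
$$N_\beta\big((2r+1)B\big)>\frac{(r+1)B|\Omega|-\alpha}{2\pi}\qquad(r=0,1,2,\dots).\tag{5}$$
*Inequality (4) fails for some bounded multiply connected Lipschitz domains.*

The method also allows variable curvature.

**Theorem D.** *Let $\overline\Omega$ be a smooth compact Riemannian disk with Gauss curvature $K_g$, let $\beta$ be smooth, and let $l\ge1$. Put $\Phi=\frac{l(l+1)}{4\pi}\int_\Omega K_g$. If $K_g\ge1$, at most $\Phi$ Dirichlet eigenvalues are $\le l(l+1)$. If $K_g\le1$, then $N_\beta(l(l+1))>\Phi-\alpha/2\pi$.*

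**Scope.** The planar Dirichlet and Neumann cases of Theorem A are due to Tang and Wang, and for these we only give a short new proof. We do not prove Pólya's conjecture for multiply connected domains, and we do not obtain Laptev's additional term $|K|/4$. On the unit sphere, for $\lambda$ not of the form $l(l+1)$, monotonicity gives (1) and (2) only up to an error $(\sqrt\lambda+1)|\Omega|/2\pi$.

### Method and credit

Tang and Wang transport the infinite sequence of $\partial$-derivatives of a Helmholtz solution around $\partial\Omega$, and follow the eigenphases of this transport along a deformation. We use a finite, curved version of their transport, regarded as a connection over all of $\Omega$. We compute an index directly, with no deformation.

The connection is built from a chain of Laplace transformations. Such a chain was used for eigenvalue comparison on the closed sphere by Lin–Wang–Xu and Ding–Ge–Li; see [QSW, §3]. Holomorphic trial functions counted by a boundary index appear, in rank one, in [FFGKS]. The Dirichlet argument is related to Hörmander's $\bar\partial$ estimate and to the index comparison of Ejiri and Micallef [EM].

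## 2. Ladders and the basic identity

In Sections 2 and 3, $\Omega\subset\mathbb C$ is a smooth Jordan domain and all data are smooth on $\overline\Omega$. Integrals and norms over $\Omega$ are Euclidean. We fix a Riemann map $\varphi:\overline{\mathbb D}\to\overline\Omega$ and parametrize $\partial\Omega$ by $\theta\mapsto\varphi(e^{i\theta})$.

Let $\nabla=d-i\mathcal A$ be a unitary connection on $\overline\Omega\times\mathbb C^n$, so that $\mathcal A$ is a Hermitian matrix of one-forms. Write $\mathcal A_\theta\,d\theta$ for its restriction to the boundary, and put
$$\nabla^\pm=\nabla_x\pm i\nabla_y,\qquad \Theta=i[\nabla_x,\nabla_y]=\tfrac12[\nabla^-,\nabla^+],\qquad Q(F)=\int_0^{2\pi}F^*(-i\partial_\theta-\mathcal A_\theta)F\,d\theta .$$
The curl of the one-form $\operatorname{Im}(F^*\nabla F)$ equals $\frac12(|\nabla^-F|^2-|\nabla^+F|^2)-F^*\Theta F$. Stokes' theorem therefore gives
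$$\|\nabla^-F\|^2-\|\nabla^+F\|^2=2\int_\Omega F^*\Theta F+2Q(F).\tag{6}$$

**Definition.** A *ladder of length $r\ge0$* consists of a real one-form $A_0$ and positive functions $V_0,\dots,V_{r-1}$. Set $V_r=0$ and $w_j=\sqrt{V_j}$. For $0\le j<r$ define
$$A_{j+1}=A_j+(\partial_y\log w_j)\,dx-(\partial_x\log w_j)\,dy .$$
The fields $B_j=\operatorname{curl}A_j$ then satisfy
$$2B_{j+1}=2B_j-\Delta\log V_j.\tag{7}$$
The *defects* and *fluxes* of the ladder are
$$\sigma_j=2B_j+V_j-V_{j-1}\quad(1\le j\le r),\qquad \Phi_p=\frac1{2\pi}\sum_{j=p}^r\int_\Omega B_j\quad(p=0,1).$$
The ladder is *exact* if all its defects vanish. In that case the sums telescope:
$$\Phi_1=\frac1{4\pi}\int_\Omega V_0,\qquad \Phi_0=\frac1{4\pi}\int_\Omega(V_0+2B_0).\tag{8}$$

Let $\nabla_j=d-iA_j$. The quadratic form to be studied is
$$\mathfrak q(u)=\int_\Omega|\nabla_0u|^2-(B_0+V_0)|u|^2 .$$
The definition of $A_{j+1}$ gives the intertwining relations
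$$\nabla_{j+1}^+(w_jf)=w_j\nabla_j^+f,\qquad \nabla_j^-(w_jf)=w_j\nabla_{j+1}^-f.\tag{9}$$
For $F=(F_0,\dots,F_r)$ define
$$(\mathcal D^+F)_j=\nabla_j^+F_j-w_jF_{j+1},\qquad(\mathcal D^-F)_j=\nabla_j^-F_j+w_{j-1}F_{j-1},$$
omitting terms whose indices are out of range.

These operators come from a unitary connection $\mathcal D=d-i\mathcal A$. Indeed, with $\nabla=\bigoplus_j\nabla_j$ and $(SF)_j=w_jF_{j+1}$, take
$$\mathcal D_x=\nabla_x+\tfrac12(S^*-S),\qquad\mathcal D_y=\nabla_y+\tfrac i2(S^*+S).$$
The diagonal entries of $\mathcal A$ are $A_0,\dots,A_r$. By (9), $[\nabla^-,S]=[\nabla^+,S^*]=0$. Hence
$$[\mathcal D^-,\mathcal D^+]=2\operatorname{diag}(B_j)+SS^*-S^*S=\operatorname{diag}(2B_0+V_0,\ \sigma_1,\dots,\sigma_r).\tag{10}$$
Since $w_j>0$ for $j<r$, we also have
$$\mathcal D^+F=0\ \text{ and }\ F_0\equiv0\quad\Longrightarrow\quad F\equiv0.\tag{11}$$

From now on $Q$ and $Q_0$ are the boundary forms of $\mathcal D$ and $\nabla_0$, and we put $P(F)=2Q(F)-Q_0(F_0)$.

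**Lemma 1.** *For every smooth $F=(u,F_1,\dots,F_r)$,*
$$\mathfrak q(u)=\|\mathcal D^+F\|^2-\sum_{j=1}^r\|(\mathcal D^-F)_j\|^2+\sum_{j=1}^r\int_\Omega\sigma_j|F_j|^2+P(F).\tag{12}$$

*Proof.* By (6) for $\mathcal D$, and (10),
$$\|\nabla_0^-u\|^2+\sum_{j\ge1}\|(\mathcal D^-F)_j\|^2-\|\mathcal D^+F\|^2=\int(2B_0+V_0)|u|^2+\sum_{j\ge1}\int\sigma_j|F_j|^2+2Q(F).$$
Since $2|\nabla_0u|^2=|\nabla_0^+u|^2+|\nabla_0^-u|^2$, identity (6) for $\nabla_0$ gives
$$\|\nabla_0^-u\|^2=\|\nabla_0u\|^2+\int B_0|u|^2+Q_0(u).$$
Substitute this into the previous line. ∎

To make $\mathfrak q$ negative we will solve $\mathcal D^+F=0$. To make it positive we will solve $(\mathcal D^-F)_j=0$ for $j\ge1$. In both cases a boundary condition controls the sign of $P$.

## 3. The counting theorem

**Theorem 2.** *Consider a ladder on $\overline\Omega$.*

*(a) If $r\ge1$ and all $\sigma_j\ge0$, then every subspace of $H_0^1(\Omega)$ on which $\mathfrak q\le0$ has dimension at most $\Phi_1$.*

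*(b) If all $\sigma_j\le0$ and $b\in C^\infty(S^1;\mathbb R)$, then $\mathfrak q(u)+\int b|u|^2d\theta\le0$ on a subspace of $C^\infty(\overline\Omega)$ of dimension greater than $\Phi_0-\frac1{2\pi}\int b\,d\theta$.*

Let $\mathcal H_+$ and $\mathcal H_-$ be the subspaces of $C^\infty(S^1;\mathbb C^n)$ with Fourier modes $\ge0$ and $<0$, respectively. Thus $\mathcal H_+$ consists of the boundary values of functions holomorphic in $\Omega$ and smooth on $\overline\Omega$. We use three classical facts.

**Frames.** For every smooth connection on $\overline\Omega\times\mathbb C^n$ there are smooth maps $g_\pm:\overline\Omega\to GL_n(\mathbb C)$ with $\nabla^\pm g_\pm=0$. To see this, extend the connection to a slightly larger domain. There $\nabla^+$ defines a holomorphic vector bundle [KM], and every such bundle on a noncompact Riemann surface is trivial [Fo, §30]. The case of $\nabla^-$ follows by conjugation.

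The solutions of $\nabla^+F=0$ are thus $g_+h$, and those of $\nabla^-F=0$ are $g_-\bar h$, with $h$ holomorphic. The Cauchy transform gives a smooth solution of $\nabla^-F=f$ for every smooth $f$. The winding numbers of $\det g_\pm$ along $\partial\Omega$ are zero.

**Birkhoff factorization** [PS, Theorem 8.1.2]. Every smooth loop $\Gamma:S^1\to GL_n(\mathbb C)$ factors as $\Gamma_-\operatorname{diag}(e^{i\kappa_j\theta})\Gamma_+$ with $\kappa_j\in\mathbb Z$. Here $\Gamma_+$ and $\Gamma_-$ are smooth loops that extend holomorphically and invertibly to the inside and to the outside of the circle (including $\infty$), respectively. Since $\Gamma_\pm\mathcal H_\pm=\mathcal H_\pm$, it follows that
$$\dim(\Gamma\mathcal H_+\cap\mathcal H_-)-\operatorname{codim}(\Gamma\mathcal H_++\mathcal H_-)=-\sum_j\kappa_j=-\operatorname{wind}\det\Gamma.\tag{13}$$

**Floquet normal form.** Let $H$ be a smooth Hermitian matrix function on $S^1$, and let $J$ be either $[0,1)$ or $(0,1]$. There are a smooth unitary loop $Y$ and a constant diagonal matrix $T$, with diagonal entries in $J$, such that
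$$Y^*(-i\partial_\theta-H)Y=-i\partial_\theta+T,\qquad\operatorname{wind}\det Y=\frac1{2\pi}\int_0^{2\pi}\operatorname{tr}H\,d\theta+\operatorname{tr}T.\tag{14}$$
Indeed, diagonalizing the monodromy gives a unitary solution of $Z'=iHZ$ with $Z(\theta+2\pi)=Z(\theta)e^{-2\pi iT}$. Take $Y=Ze^{i\theta T}$.

By Fourier expansion, the quadratic form of $-i\partial_\theta-H$ is

- nonnegative on $Y\mathcal H_+$, and positive definite there if $J=(0,1]$;
- nonpositive on $Y\mathcal H_-$, and negative definite there if $J=[0,1)$.

Note also that $T=0$ for $J=[0,1)$ if and only if $T=I$ for $J=(0,1]$.

*Proof of Theorem 2(a).* Write $F=(u,F')$, and let $\mathcal D'=d-i\mathcal A'$ be the compression of $\mathcal D$ to the components $1,\dots,r$. Apply (14) to $H=\mathcal A'_\theta$, with either choice of $J$. Then $\operatorname{wind}\det Y=\Phi_1+\operatorname{tr}T$.

Call a smooth function $u$ vanishing on $\partial\Omega$ *good* if there is a smooth $F'$ with
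$$\mathcal D'^-F'=(-w_0u,0,\dots,0),\qquad F'|_{\partial\Omega}\in Y\mathcal H_+.\tag{15}$$
The equation says that $(\mathcal D^-F)_j=0$ for $j\ge1$. Since $u$ vanishes on the boundary, $P(F)=2\int F'^*(-i\partial_\theta-H)F'\,d\theta$. So (12) gives
$$\mathfrak q(u)\ge\|\mathcal D^+F\|^2+P(F),\qquad P(F)\ge0.\tag{16}$$

Let $g_-$ be a frame for $\mathcal D'$, and let $\overline{\mathcal H_+}$ denote the complex conjugate of $\mathcal H_+$. If $u=0$ in (15), then (16) and (11) force $F'=0$. Therefore
$$Y\mathcal H_+\cap g_-\overline{\mathcal H_+}=\{0\}.$$
The conjugate-linear bijection $f\mapsto e^{-i\theta}\,\overline{Y^{-1}f}$ carries these two spaces onto $\mathcal H_-$ and $\Gamma\mathcal H_+$, where $\Gamma=e^{-i\theta}\,\overline{Y^{-1}g_-}$. By (13), their sum has codimension
$$d=\operatorname{wind}\det\Gamma=\Phi_1+\operatorname{tr}T-r.\tag{17}$$
The differential equation in (15) always has a solution, and its boundary value is determined modulo $g_-\overline{\mathcal H_+}$. Hence being good imposes at most $d$ linear conditions on $u$.

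Now choose $J=(0,1]$, so that $d\le\Phi_1$. Let $E$ be the span of the Dirichlet eigenfunctions of $\mathfrak q$ with eigenvalue $\le0$. These functions are smooth on $\overline\Omega$. If $u\in E$ is good, then (16) gives $\mathcal D^+F=0$ and $P(F)=0$. By definiteness, $F$ vanishes on $\partial\Omega$. As $F$ is holomorphic in a suitable frame, $F=0$. Thus $\dim E\le d\le\Phi_1$, and (a) follows by min–max. ∎

*Proof of Theorem 2(b).* Let $C=\operatorname{diag}(1,\sqrt2,\dots,\sqrt2)$, and let $\Pi$ be the projection onto component $0$. With $G=CF|_{\partial\Omega}$,
$$P(F)+\int b|F_0|^2d\theta=\int G^*(-i\partial_\theta-H)G\,d\theta,\qquad H=C^{-1}\big(2\mathcal A_\theta-(A_{0,\theta}+b)\Pi\big)C^{-1}.$$
Here $\operatorname{tr}H=\sum_{j=0}^rA_{j,\theta}-b$. Apply (14) to this $H$, with either choice of $J$, and put
$$\mathcal K=\{F:\ \mathcal D^+F=0,\ \ CF|_{\partial\Omega}\in Y\mathcal H_-\}.$$
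Let $g_+$ be a frame for $\mathcal D$. Formula (13) with $\Gamma=Y^{-1}Cg_+$ gives
$$\dim\mathcal K\ge\Phi_0-\frac1{2\pi}\int b\,d\theta+\operatorname{tr}T.\tag{18}$$
The map $F\mapsto u=F_0$ is injective on $\mathcal K$ by (11). By (12), every $F\in\mathcal K$ satisfies
$$\mathfrak q(u)+\int b|u|^2d\theta\ \le\ -\sum_{j\ge1}\|(\mathcal D^-F)_j\|^2\ \le\ 0.\tag{19}$$
The first inequality is strict if $J=[0,1)$ and $F\ne0$. Choosing instead $J=(0,1]$ makes $\operatorname{tr}T>0$, which proves (b). ∎

## 4. Rough domains and limits of ladders

Let $A$ be a smooth real one-form on an open set $U\subset\mathbb C$, and let $B=\operatorname{curl}A$. Call $(A,V)$ *admissible* if $V$ is a locally uniform limit of the functions $V_0$ of exact ladders on $U$ with $A_0=A$. Put
$$\mathfrak q_{A,V}(u)=\int_\Omega|du-iAu|^2-(B+V)|u|^2 .$$

**Proposition 3.** *Let $(A,V)$ be admissible on $U$, and let $\Omega\subset U$ be a simply connected domain.*

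*(a) If $V>0$, every finite-dimensional subspace of $C_c^\infty(\Omega)$ on which $\mathfrak q_{A,V}$ is negative definite has dimension less than $\frac1{4\pi}\int_\Omega V$.*

*(b) If $\Omega\Subset U$ is Lipschitz and $\beta\in L^\infty(\partial\Omega;\mathbb R)$, then $\mathfrak q_{A,V}(u)+\int_{\partial\Omega}\beta|u|^2|dz|\le0$ on a subspace of $H^1(\Omega)$ of dimension greater than*
$$\Psi=\frac1{4\pi}\int_\Omega(V+2B)-\frac1{2\pi}\int_{\partial\Omega}\beta\,|dz| .$$

*Proof.* (a) The subspace is supported in a smooth Jordan domain $\Omega'\Subset\Omega$. The forms of the approximating ladders are eventually negative definite on it. By Theorem 2(a) and (8), its dimension is at most $\frac1{4\pi}\int_{\Omega'}V<\frac1{4\pi}\int_\Omega V$.

(b) Let $\varphi:\mathbb D\to\Omega$ be a Riemann map. Since $\partial\Omega$ is a chord-arc curve, Lavrentiev's theorem shows that $\varphi'$ belongs to the Hardy space of some exponent $p>1$; see [JK]. By the Hardy–Littlewood embedding [Vu], $\varphi'\in L^{2p}(\mathbb D)$.

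Composition with $\varphi$ identifies the Sobolev spaces $H^1(\Omega)$ and $H^1(\mathbb D)$, by conformal invariance and the Poincaré inequality. It respects traces, by density of the functions continuous up to the boundary. The form becomes
$$\int_{\mathbb D}|dv-i(\varphi^*A)v|^2-|\varphi'|^2\big((B+V)\circ\varphi\big)|v|^2+\int_{S^1}b|v|^2d\theta,\qquad b=|\varphi'|\,\beta\circ\varphi\in L^p(S^1).\tag{20}$$

Let $t_n\uparrow1$ and $\varphi_n(z)=\varphi(t_nz)$. Then $\varphi_n\to\varphi$ uniformly and $\varphi_n'\to\varphi'$ in $L^{2p}(\mathbb D)$. Use the $n$-th approximating ladder on the smooth domain $\varphi_n(\mathbb D)$. Choose smooth $b_n\to b$ in $L^p(S^1)$. After adding constants that tend to zero, we may assume that the bound in Theorem 2(b) equals $\Psi$ for every $n$.

Pulling back by $\varphi_n$ gives forms on $H^1(\mathbb D)$, each nonpositive on a subspace of dimension greater than $\Psi$. The space $H^1(\mathbb D)$ maps compactly into $L^q(\mathbb D)$ and $L^q(S^1)$ for every $q<\infty$. By Hölder's inequality, these forms converge in norm to (20). Moreover, (20) is represented on $H^1(\mathbb D)$ by the identity plus a compact operator. By continuity of the min–max values, this operator has more than $\Psi$ nonpositive eigenvalues. ∎

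## 5. Proofs of the inequalities

### 5.1. The sphere and variable curvature

Write the metric as $\rho|dz|^2$, so that $\Delta\log\rho=-2K_g\rho$. Take
$$r=l,\qquad A_0=0,\qquad V_j=\big(l(l+1)-j(j+1)\big)\rho .$$
By (7), $B_j=jK_g\rho$. Hence
$$\sigma_j=2j(K_g-1)\rho,\qquad\Phi_0=\Phi_1=\frac{l(l+1)}{4\pi}\int_\Omega K_g\rho,\qquad\mathfrak q(u)=\int_\Omega|\nabla u|^2-l(l+1)\rho|u|^2 .$$
Theorem 2, in a global isothermal coordinate, now gives Theorem D.

On the unit sphere this ladder is exact. Project stereographically from a point outside $\Omega$, or outside $\overline\Omega$ in the Lipschitz case. Proposition 3 and scaling give Theorem A for $K>0$. The case $\lambda=0$ of (2), for every $K$, comes from the ladder with $r=0$ and $A_0=0$.

If $|\Omega|=2\pi$ and $k=l(l+1)/2$, then (1) and (2) read $N_D(l(l+1))<k<N_0(l(l+1))$. These are the inequalities of Theorem B.

### 5.2. Constant magnetic field

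Take $A_0=A$ and $V_j=2(r-j)B$. Then $B_j=B$ for all $j$, the ladder is exact, and $B_0+V_0=(2r+1)B$. Proposition 3(b) gives (5). Proposition 3(a) gives
$$N_D\big((2r+1)B\big)\le\frac{rB|\Omega|}{2\pi}\qquad(r\ge1).$$
This also holds for $r=0$, because the Dirichlet operator is bounded below by $B$. Since $\mathfrak B=rB/2\pi$ on $((2r-1)B,(2r+1)B]$, inequality (4) follows.

### 5.3. The hyperbolic and Euclidean planes

Let $K\le0$. We realize $\mathbb M_K$ as $U=\{1+K|z|^2>0\}$ with $\rho=4(1+K|z|^2)^{-2}$. Fix $\lambda>0$ and put
$$c_j=\lambda-Kj(j+1)>0\qquad(j\in\mathbb Z).$$
The natural ladder $V_j=c_j\rho$ never terminates. We approximate it by finite exact ladders, using the classical solution of the Toda equations by Gram determinants.

**Lemma 4.** *The pair $(0,\lambda\rho)$ is admissible on $U$.*

*Proof.* Let $e_{-n},\dots,e_n$ be an orthonormal basis of $\mathbb C^{2n+1}$. Define $Xe_j=\sqrt{c_j}\,e_{j+1}$ for $j<n$, and $Xe_n=0$. Put
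$$v_j(z)=e^{zX}e_j,\qquad\omega_j=v_{-n}\wedge\dots\wedge v_j,\qquad\tau_j=|\omega_j|^2>0 .$$
Then $\tau_n=1$, and we set $\tau_{-n-1}=1$.

*The equations.* We have $\omega_j'=\sqrt{c_j}\;\omega_{j-1}\wedge v_{j+1}$. Projecting $v_j$ and $v_{j+1}$ onto the orthogonal complement of the preceding vectors gives
$$|\omega_j|^2|\omega_j'|^2-|\langle\omega_j',\omega_j\rangle|^2=c_j\tau_{j-1}\tau_{j+1}.$$
Therefore
$$U_j:=\Delta\log\tau_j=4c_j\frac{\tau_{j-1}\tau_{j+1}}{\tau_j^2}>0\qquad(-n\le j<n).\tag{21}$$

Let $X$ act on exterior powers as a derivation. It raises the sum of the indices by one, so the vectors $X^m\omega_j(0)$ are mutually orthogonal. With $t=|z|^2$,
$$\tau_j=\sum_{m\ge0}\frac{|X^m\omega_j(0)|^2}{(m!)^2}\,t^m,\tag{22}$$
and (21) becomes
$$\frac d{dt}\Big(t\frac d{dt}\log\tau_j\Big)=c_j\frac{\tau_{j-1}\tau_{j+1}}{\tau_j^2},\qquad\tau_j(0)=1.\tag{23}$$
This system determines the Taylor coefficients of order $m+1$ from those of order at most $m$. So it has only one formal power series solution. The same is true of the infinite system with $j\in\mathbb Z$.

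*Exactness.* Since $c_{-1-j}=c_j$, uniqueness gives $\tau_{-1-j}=\tau_j$. In particular $U_{-1}=U_0$. Put $U_n=0$, and take the ladder of length $n$ with $A_0=0$ and $V_j=U_j$ for $0\le j<n$. By (21),
$$\Delta\log U_j=U_{j-1}-2U_j+U_{j+1}.$$
Starting from $2B_0=0=U_{-1}-U_0$, induction in (7) gives $2B_j=U_{j-1}-U_j$ for $0\le j\le n$. So the ladder is exact.

*Convergence.* On an ordered wedge of basis vectors, $X$ acts by moving an occupied index $i$ to a vacant index $i+1$, with positive coefficient $\sqrt{c_i}$. Increasing $n$ only allows more sequences of moves. A sequence of $m$ moves starting from $\omega_j(0)$ involves only indices in $[j-m,j+m]$. Thus each coefficient in (22) is nonnegative, nondecreasing in $n$, and eventually constant.

The limiting series solve the infinite system (23). By substitution and uniqueness, they are the Taylor series of
$$\tau_j^\infty=(1+Kt)^{c_j/K},$$
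read as $e^{c_jt}$ when $K=0$. The substitution uses $c_{j-1}-2c_j+c_{j+1}=-2K$. Monotone convergence of the coefficients gives $\tau_j\to\tau_j^\infty$ locally uniformly on $U$. By (21), $U_0\to4\lambda(1+Kt)^{-2}=\lambda\rho$ locally uniformly. ∎

Proposition 3 now gives (1) and (2) for $K\le0$. Taking $\lambda=4\pi k/|\Omega|$ in (1) and $\lambda=(4\pi k+2\alpha)/|\Omega|$ in (2) gives (3). This completes the proof of Theorem A.

## 6. The case of equality in Theorem B

Let $\Omega$ be smooth, simply connected and of area $2\pi$, and suppose that $\lambda_k$ or $\mu_k$ equals $l(l+1)=2k$. Use a stereographic coordinate with $\overline\Omega\subset\mathbb C$ and $\rho=4(1+|z|^2)^{-2}$. Take the ladder of §5.1, for which $\Phi_0=\Phi_1=k$.

Call $F$ *special* if $\mathcal D^+F=0$ and $(\mathcal D^-F)_j=0$ for $j\ge1$. Let $n=l$ in the Dirichlet case and $n=l+1$ in the Neumann case.

**Step 1. There are $n$ independent special $F$ for which $u=F_0$ satisfies the boundary condition.**

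In the Dirichlet case, the space $E$ in the proof of Theorem 2(a) has dimension at least $k$. For $J=(0,1]$ we showed that $\dim E\le k+\operatorname{tr}T-l$, so $T=I$. For $J=[0,1)$ we therefore have $T=0$, and $d=k-l$ in (17). So $E$ contains an $l$-dimensional space of good functions. By (16), the corresponding $F$ are special.

In the Neumann case, at most $k$ eigenvalues lie below $l(l+1)$. For $J=[0,1)$, (18) and the strict form of (19) force $T=0$. For $J=(0,1]$ we therefore have $\dim\mathcal K\ge k+l+1$. Consider those $F\in\mathcal K$ for which $u$ is orthogonal to all eigenfunctions with eigenvalue below $l(l+1)$. They form a space of dimension at least $l+1$, on which $\mathfrak q(u)\ge0$. By (19), they are special and $\mathfrak q(u)=0$. Hence each such $u$ lies in the Neumann eigenspace.

**Step 2. Special sections are parametrized by holomorphic functions.**

By (9),
$$\nabla_j^+=\rho^{j/2}\circ2\bar\partial\circ\rho^{-j/2},\qquad\nabla_j^-=\rho^{-j/2}\circ2\partial\circ\rho^{j/2}.$$
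So a special $F$ has $F_l=\rho^{l/2}f$ with $f$ holomorphic, and $F_{j-1}=-w_{j-1}^{-1}\nabla_j^-F_j$.

Conversely, these formulas define a special $F$ for every holomorphic $f$. Indeed, (10) gives $(\mathcal D^-\mathcal D^+F)_j=(\mathcal D^+\mathcal D^-F)_j=0$ for $j\ge1$. Starting from $(\mathcal D^+F)_l=0$, downward induction gives $\mathcal D^+F=0$.

For special $F$ we have $\Delta u=\nabla_0^-(w_0F_1)=w_0\nabla_1^-F_1=-l(l+1)\rho u$. By (11), $u\not\equiv0$ when $f\not\equiv0$.

Put $m=\bar z/(1+|z|^2)$, so that $\partial\log\rho=-2m$ and $\partial m=-m^2$. After multiplying $f$ by a fixed constant,
$$u=(\partial-2m)(\partial-4m)\cdots(\partial-2lm)f=\sum_{i=0}^la_im^if^{(l-i)}=:L_mf .$$
The $a_i$ are constants, with $a_0=1$ and $a_1=-2k$. Write $\dot L_mf=\sum_{i\ge1}ia_im^{i-1}f^{(l-i)}$. Then
$$\partial u=L_mf'-m^2\dot L_mf,\qquad\bar\partial u=(\bar\partial m)\dot L_mf .$$

Along a curve with tangent vector $\zeta$, the Neumann condition is $\zeta\,\partial u=\bar\zeta\,\bar\partial u$. The derivative $m'=dm/dz$ along the curve equals $-m^2+(\bar\zeta/\zeta)\bar\partial m$. So the boundary conditions on any smooth curve are
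$$L_mf=0\quad\text{(Dirichlet)},\qquad L_mf'-(2m^2+m')\dot L_mf=0\quad\text{(Neumann)}.\tag{24}$$
Both have the form $f^{(n)}-2km\,f^{(n-1)}+\text{(lower order terms)}=0$.

**Step 3. The boundary values of $m$ extend meromorphically.**

Let $f_1,\dots,f_n$ be the holomorphic functions given by Steps 1 and 2. They are smooth on $\overline\Omega$, and their Wronskian $W$ is not identically zero. By (24), $W'=2kmW$ on $\partial\Omega$. Thus $W$ has no zero on $\partial\Omega$, since otherwise it would vanish along the whole boundary.

The function $M=W'/(2kW)$ is meromorphic in $\Omega$ and equals $m$ on $\partial\Omega$. Since $\bar\partial m=\rho/4$, the number of zeros of $W$ is
$$\frac{2k}{2\pi i}\oint_{\partial\Omega}m\,dz=\frac{2k}\pi\int_\Omega\bar\partial m=\frac{k|\Omega|}{2\pi}=k .$$
With $M$ in place of $m$, equation (24) holds for each $f_i$ throughout $\Omega$. Indeed, its left side is meromorphic and vanishes on $\partial\Omega$.

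**Step 4. $M$ has only one pole.**

Let $p$ be a zero of $W$, of order $q$. Then $M=s/(z-p)+O(1)$ with $s=q/(2k)\in(0,\frac12]$. Choose the basis $f_i$ to have distinct orders of vanishing $x_1,\dots,x_n$ at $p$. Then
$$q=\sum_ix_i-\frac{n(n-1)}2.\tag{25}$$
Substituting $m=s/z$ and $f=z^x$ in (24) gives $R(x)z^{x-n}$, where $R$ is a monic polynomial of degree $n$. The lowest order terms at $p$ show that $x_1,\dots,x_n$ are its roots.

Now consider the spherical cap $\{|z|^2/(1+|z|^2)<s\}$. On its boundary, $m=s/z$. For an integer $\nu\ge-l$, the function $L_mz^{\nu+l}$ is a nonzero smooth solution of $-\Delta u=l(l+1)\rho u$ with angular dependence $e^{i\nu\arg z}$. Such a solution is unique up to a scalar. By (24), it satisfies the boundary condition on the cap exactly when $R(\nu+l)=0$.

This cannot happen for $\nu\ge l+1$, because the Rayleigh quotient would be at least $\nu^2>l(l+1)$. So the numbers $\nu_i=x_i-l$ lie in $[-l,l]$. By complex conjugation, they form a set symmetric about $0$. Using (25), for both values of $n$ we get
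$$0=\sum_i\nu_i=q+\frac{n(n-1)}2-nl=q-k .$$
Hence $p$ is the only zero of $W$.

**Step 5. Conclusion.**

Since $1-zm=(1+|z|^2)^{-1}$, on $\partial\Omega$ we have
$$\frac{|z-p|^2}{1+|z|^2}=(z-p)\big((1+\bar pz)M-\bar p\big).$$
The right side is holomorphic in $\Omega$ and real on $\partial\Omega$, so it is constant. The left side is a constant multiple of the squared chordal distance from $p$. Thus $\partial\Omega$ is a circle. As $|\Omega|=2\pi$, the domain is a hemisphere. This completes the proof of Theorem B. ∎

## 7. Failure of the magnetic inequality for perforated domains

It remains to prove the last assertion of Theorem C. By scaling, take $B=1$. For an integer $L$, let $H_L$ be the magnetic Dirichlet operator on $(0,L)^2$, and let $E_L$ be its spectral subspace below $2$. The density of states formula [FLW, Proposition 3.1] gives $\dim E_L=(1+o(1))L^2/2\pi$ as $L\to\infty$.

Let $\Omega_L$ be the square with a closed disk of radius $\varepsilon<1/16$ removed from the centre of each unit cell. Let $\chi$ vanish on these disks, equal $1$ outside the concentric disks of radius $\sqrt\varepsilon$, and interpolate logarithmically. The integral $\delta(\varepsilon)$ of $|\nabla\chi|^2+(1-\chi)^2$ over one cell tends to $0$ with $\varepsilon$.

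By interior elliptic regularity, the supremum of $|u|^2$ on the central disk of radius $1/4$ of a cell is at most $C_0\int_{\rm cell}(|u|^2+|H_Lu|^2)$. By magnetic translation, $C_0$ does not depend on the cell. Summing over the cells gives
$$\|u\nabla\chi\|^2+\|(1-\chi)u\|^2\le5C_0\,\delta(\varepsilon)\|u\|^2\qquad(u\in E_L).$$

Fix $\varepsilon$ sufficiently small, independently of $L$. Then $u\mapsto\chi u\in H_0^1(\Omega_L)$ is injective on $E_L$, and the Rayleigh quotient on its range is less than $3$. Hence, on $\Omega_L$ with $L$ large,
$$N_D(3)\ge(1+o(1))\frac{L^2}{2\pi}>(1-\pi\varepsilon^2)\frac{L^2}{2\pi}=\mathfrak B(3)\,|\Omega_L| .$$
This completes the proof of Theorem C. ∎
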